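\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\T{\mathbb T}\def\W{\mathbb W}
\def\cR{\mathcal R}\def\cG{\mathcal G}\def\cU{\mathcal U}\def\cX{\mathcal X}
\def\ve{\varepsilon}\def\vp{\varphi}\def\la{\langle}\def\ra{\rangle}
\def\bg{\mathbf g}\def\bq{\bar q}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Optimal conditions for forced circle flows]{Optimal arithmetic conditions for rotations reducibility of quasiperiodically forced circle flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
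We determine all base frequencies $(1,\alpha)$ for which analytic quasiperiodically forced circle flows close to a rotation, with fibred rotation number Diophantine with respect to the base, are rotations reducible. For $C^\infty$ conjugacies the necessary and sufficient condition is the convergence of a nonlinear analogue of the Brjuno sum. For analytic conjugacies it is the Brjuno condition itself.
\end{abstract}
\maketitle

\section{Introduction}

Let $\T=\R/2\pi\Z$ and $\omega=(1,\alpha)$, with $\alpha\in(0,1)$ irrational. A real analytic function $F$ on $\T\times\T^2$ defines the quasiperiodically forced circle flow
\[
(\omega,F):\qquad \dot\theta=F(\theta,\vp),\quad \dot\vp=\omega .
\]
The flow is $C^\infty$ (resp.\ $C^\omega$) \emph{rotations reducible} if a diffeomorphism of that class conjugates it to a flow $(\omega,G(\vp))$. It is \emph{linearizable} if $G$ can be taken constant. We write $\|\cdot\|_{s,r}$ for the supremum norm on $\W_{s,r}=\{|\im\theta|<s,\ |\im\vp_i|<r\}$. We write $\rho\in DC_\omega(\gamma,\tau)$ if
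\[
|l\rho+k\cdot\omega|\ge\gamma(|k|+|l|)^{-\tau}\qquad\text{for all }k\in\Z^2,\ l\in\Z\setminus\{0\}.
\]
This condition places no restriction on $\alpha$. The question studied here is for which $\alpha$ a flow close to a constant, with fibred rotation number in $DC_\omega(\gamma,\tau)$, must be rotations reducible.

Let $p_n/q_n$ be the convergents of $\alpha$. For unforced circle diffeomorphisms, the local theory of Arnold \cite{Ar} and the global theory of Herman \cite{He79} were completed by Yoccoz \cite{Yo}. He showed that the Brjuno condition $\sum q_n^{-1}\ln q_{n+1}<\infty$ is exactly what local analytic linearization requires. For forced flows, classical KAM theory gives analytic linearization when $\alpha$ is a Brjuno number (see \cite{Po}). For projective actions of linear systems no condition on $\alpha$ is needed. This is due to Avila, Fayad and Krikorian \cite{AFK} and Hou and You \cite{HY}; see \cite{AF} for smooth cocycles.

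The closest earlier work is that of Krikorian, Wang, You and Zhou \cite{KWYZ}. They proved local $C^\infty$ rotations reducibility of nonlinear flows when $\ln\ln q_{n+1}=O(\ln q_n)$, and asked whether every irrational $\alpha$ is allowed. They also recalled the problem of deciding whether the Brjuno condition is optimal in nonlinear settings other than Yoccoz's; see also \cite{Bo}.

We find the exact condition in both regularity classes. Put
\begin{equation}\label{defR}
\Theta_n(x)=x+\frac{\ln(q_n+xq_{n+1})}{q_n},\qquad
\cR_n=\lim_{N\to\infty}\Theta_n\circ\Theta_{n+1}\circ\dots\circ\Theta_N(0),
\end{equation}
and $\cR(\alpha)=\cR_0\in(0,\infty]$. The limit is increasing. Let $\cX_\rho$ be the set of real analytic $f$ with $\|f\|_{s,r}<\infty$ such that $(\omega,\rho+f)$ has fibred rotation number $\rho$. It is a complete metric space containing $0$.

\begin{Theorem}\label{smooth}
Let $s,r>0$.
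\begin{enumerate}
\item[(a)] Suppose $\cR(\alpha)<\infty$. For all $\gamma>0$ and $\tau>2$ there is $\ve>0$ such that every flow $(\omega,\tilde\rho+f)$ with $\tilde\rho\in\R$, $\|f\|_{s,r}\le\ve$ and fibred rotation number in $DC_\omega(\gamma,\tau)$ is $C^\infty$ rotations reducible.
\item[(b)] Suppose $\cR(\alpha)=\infty$. For Lebesgue almost every $\rho$, the set of $f$ for which $(\omega,\rho+f)$ is $C^\infty$ rotations reducible is meagre in $\cX_\rho$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{analytic}
Let $s,r>0$.
\begin{enumerate}
\item[(a)] If $\alpha$ is a Brjuno number, Theorem \ref{smooth}(a) holds with the conclusion that the flow is $C^\omega$ linearizable.
\item[(b)] If $\alpha$ is not a Brjuno number, then for almost every $\rho$ the set of $f$ for which $(\omega,\rho+f)$ is $C^\omega$ rotations reducible is meagre in $\cX_\rho$.
\end{enumerate}
\end{Theorem}

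For each $\tau>2$, almost every $\rho$ lies in some $DC_\omega(\gamma,\tau)$, and the parts (b) give arbitrarily small counterexamples. So the local theorem holds with smooth conjugacies if and only if $\cR(\alpha)<\infty$, and with analytic conjugacies if and only if $\alpha$ is Brjuno. Theorem \ref{analytic}(a) is classical and is included for completeness.

\begin{Remark}\label{class}
We have $\cR(\alpha)<\infty$ if $\alpha$ is Brjuno, and also if $\ln\ln q_{n+1}=O((\ln q_n)^A)$ for some $A\ge1$. The case $A=1$ is that of \cite{KWYZ}. Conversely, $\cR(\alpha)<\infty$ implies P\'erez-Marco's condition $\sum q_n^{-1}\ln\ln q_{n+1}<\infty$, and is strictly stronger. See Section \ref{arith}.
\end{Remark}

\begin{Remark}
Approximating the conjugacy and $G$ by trigonometric polynomials shows that the flows in Theorem \ref{smooth}(a) are $C^\infty$ limits of $C^\omega$ linearizable flows. So the second assertion of \cite[Theorem 1.1]{KWYZ} also holds whenever $\cR(\alpha)<\infty$.
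\end{Remark}

\begin{Remark}
The parts (b) are proved for an explicit set of $\rho$ of full measure. We do not prove them for every $\rho\in DC_\omega(\gamma,\tau)$, and we do not exclude conjugacies of low regularity.
\end{Remark}

\section{Notations and preliminaries}

\subsection{Continued fraction expansion}
We use the $\ell^1$ norm for integer vectors and for the degree of trigonometric polynomials. The distance from $x$ to $\Z$ is $\|x\|_\Z$. An index $n$ is called a \emph{level}. Put
\[
k_n=(-p_n,q_n),\qquad \delta_n=k_n\cdot\omega,\qquad \ell_n=q_n^{-1}\ln q_{n+1}.
\]
Then $(k_{n-1},k_n)$ is a basis of $\Z^2$, and
\[
q_n\le|k_n|\le2q_n,\quad q_{n+2}\ge2q_n,\quad |\delta_{n+2}|\le\tfrac12|\delta_n|,\quad \tfrac1{2q_{n+1}}<|\delta_n|<\tfrac1{q_{n+1}}.
\]
Moreover
\begin{equation}\label{div}
|k\cdot\omega|\ge\frac1{2q_n}\quad\text{if }0<|k|<q_n,\ \text{ or if }|k|\le \frac{q_{n+1}}2\text{ and }k\notin\Z k_n .
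\end{equation}
The first case is the best approximation property. In the second, $k\cdot(q_n,p_n)$ is a nonzero integer within $|k||\delta_n|$ of $q_nk\cdot\omega$.

\subsection{The arithmetic condition}\label{arith}

\begin{Lemma}\label{super}
$\cR(\alpha)<\infty$ if and only if some sequence $r_n\in[0,\infty)$ satisfies $r_n\ge\Theta_n(r_{n+1})$ for all large $n$. In that case $\cR_n=\Theta_n(\cR_{n+1})$ and $\cR_n\downarrow0$.
\end{Lemma}
\begin{proof}
The maps $\Theta_n$ are continuous and increasing. Hence $\cR_n=\Theta_n(\cR_{n+1})$, and $\cR_n\le r_n$ for every such sequence and all large $n$. If the $\cR_n$ are finite, then $\cR_n-\lim_j\cR_j$ is such a sequence, so the limit is $0$.
\end{proof}

For the first two claims of Remark \ref{class}, take $r_n=2\sum_{j\ge n}\ell_j$ and $r_n=C\sum_{j\ge n}(\ln q_j)^A/q_j$ respectively. If $\cR(\alpha)<\infty$, then $h_n=q_n\cR_n$ satisfies $h_n\ge\ln q_n$ and $q_n(\cR_n-\cR_{n+1})\ge\ln h_{n+1}$. This gives P\'erez-Marco's condition. It also gives $h_{n+1}\le e^{h_n}$, which is incompatible with $h_n\ge\ln q_n$ when $\ln\ln q_{n+1}\sim\sqrt{q_n}$.

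\subsection{The fibred rotation number and changes of variables}
The fibred rotation number is $\lim\theta(T)/T$ along lifted orbits. It is independent of the orbit, and it is monotone and $C^0$-continuous in $F$. It is invariant under the real changes of variables below \cite{He83}.

Fix $\rho$. Write $z=(\theta,\vp)$, $\partial_\omega=\omega\cdot\partial_\vp$ and $X_f=(\rho+f)\partial_\theta+\partial_\omega$. Functions may be complex valued, and \emph{real} means real on $\T^3$. We abbreviate $\W_{\sigma,\sigma}$ to $\W_\sigma$. A \emph{fibred map} has the form $H(z)=(\theta+h(z),\vp)$ with $h$ periodic. It acts by
\begin{equation}\label{pull}
H^*X_f=X_P,\quad P=\frac{f\circ H-X_0h}{1+\partial_\theta h};\qquad H^*v:=\frac{v\circ H}{1+\partial_\theta h}.
\end{equation}
Adding $v$ to $f$ thus adds $H^*v$ to $P$. We write $H_*=(H^{-1})^*$ and $T_\psi(z)=(\theta+\psi(\vp),\vp)$. The \emph{primitive} of a set of modes of $g(\vp)$ is $\psi=\sum\hat g(k)e^{ik\cdot\vp}/(ik\cdot\omega)$, summed over that set. Conjugation by $T_\psi$ removes these modes.

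A rotations reducible flow is reducible by a fibred map of the same regularity. Indeed, it has a positive invariant density of that regularity. The $\theta$-mean of the density is constant, say $1$, so the density can be written $1+\partial_\theta h$. Invariance then says that $X_f(\theta+h)$ does not depend on $\theta$.

Let $[P]$ be the mean of $P$ in $\theta$, and $\la P\ra$ its mean over $\T^3$. Let $\cG$ multiply the Fourier mode $(l,k)$ by $1/i(l\rho+k\cdot\omega)$ if $l\ne0$, and by $0$ if $l=0$. Then $X_0\cG P=P-[P]$.

\section{Outline of the proof}

Averaging in $\theta$ turns a perturbation of size $\ve$ into a function $g(\vp)$, up to an error $\exp(-\ve^{-\nu})$. Let $\psi$ be the primitive of the modes $|k|<q_{n+1}$ of $g$. On a strip of width $r_{n+1}$ we have roughly $|\im\psi|\le\ve r_{n+1}q_{n+1}$. Once the modes below $q_n$ are gone, we can make $\ve$ as small as $e^{-cq_n(r_n-r_{n+1})}$ by narrowing the strip. Comparing the two quantities leads to \eqref{defR}, and to the parts (a). Two devices here come from \cite{KWYZ}: estimating only $\im\psi$, and undoing the maps $T_\psi$ at the end. The averaging is of Neishtadt's type \cite{Ne}. The recursion \eqref{defR} resembles those behind Yoccoz's condition $\mathcal H$ \cite{Yo} and Cheraghi's model \cite{Ch}.

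For the parts (b) we show that these losses really occur. By Baire's theorem we may assume that the conjugacies are bounded in some $C^p$ on an open subset of $\cX_\rho$. A large coefficient $\hat g(k_m)$ makes $\nabla\psi$ large. In the new coordinates, a perturbation $e^{\pm il\theta}$ of low degree then becomes a wave $e^{\pm il(\theta+\psi)}$ of high frequency. Two such waves interact at second order and produce an unusually large $\hat g(k_n)$ at a later level. This is Section \ref{create}.

The terms $\ell_n$ may be too small individually for this argument. To add them up, we work in Section \ref{accum} with a family of flows depending on a complex parameter. The perturbation is small for real parameters, and as large as the normal form permits for some complex ones. Convexity measures the gap between the two regimes, and each level that matters reduces it by $\ell_n/4$. The use of subharmonicity in a complex parameter for small divisor problems goes back to Il'yashenko and P\'erez-Marco; see \cite{PM}.

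\section{The inductive step}\label{kam}

In this section $\rho\in DC_\omega(\gamma,\tau)$ and $s,r\le1$. Put $\nu=1/(30(\tau+4))$ and $D=4/\nu$. ``Small'' and ``large'' do not depend on $\alpha$.

\subsection{Basic proposition}

\begin{Proposition}\label{NF}
Let $\ve$ be small, $\ve^\nu<\min(s,r)$ and $\|P\|_{s,r}\le\ve$. There is a fibred map $H:\W_{s-\ve^\nu,r-\ve^\nu}\to\W_{s,r}$ with $H^*X_P=X_{g+R}$, where $g=g(\vp)$. On its domain,
\begin{gather*}
|h|,\ |\partial_\theta h|\le\ve^{3/4},\qquad |g|\le2\ve,\qquad |R|\le\exp(-\ve^{-\nu}),\\
|g-[P]|\le\ve^{9/5},\qquad \big|g-[P]-[\partial_\theta P\,\cG P]\big|\le\ve^{5/2}.
\end{gather*}
For fixed $\ve$, the construction is holomorphic in $P$, preserves reality, and commutes with restriction to smaller strips.
\end{Proposition}
\begin{proof}
We make $N=\lceil\ve^{-\nu}\rceil$ steps, each losing width $d=\ve^\nu/N$. Start from $g_0=0$ and $R_0=P$. Conjugate $X_{g_j+R_j}$ by the fibred map $H_j$ with $h_j=\cG R_j$. By \eqref{pull} the result is $X_{g_{j+1}+R_{j+1}}$, where
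\[
g_{j+1}=g_j+[R_j],\qquad R_{j+1}=\frac{R_j\circ H_j-R_j-g_{j+1}\partial_\theta h_j}{1+\partial_\theta h_j}.
\]
On the smaller strip, $d^{-1}|h_j|+|\partial_\theta h_j|\le Cd^{-\tau-4}\|R_j\|\le C\ve^{-1/15}\|R_j\|$. Inductively, $\|g_{j+1}\|\le2\ve$ and $\|R_{j+1}\|\le\ve^{9/10}\|R_j\|$. Also $R_1=\partial_\theta P\,h_0-[P]\partial_\theta h_0+O(\ve^{14/5})$, and the second term has zero mean in $\theta$. Take $H=H_0\circ\dots\circ H_{N-1}$, $g=g_N$ and $R=R_N$.
\end{proof}

\subsection{KAM step}

\begin{Lemma}\label{step}
Let $q_n$ be large, $\ve\le q_n^{-D}$, $s,r>q_n^{-2}$ and $\|P\|_{s,r}\le\ve$. Take $H,g$ from Proposition \ref{NF}, and let $\psi$ be the primitive of the modes $0<|k|<q_{n+1}$ of $g$. On the strip of width $r'=r-q_n^{-2}$ we have $|\psi|+|\nabla\psi|\le q_{n+1}\ve^{3/4}$. If $|\im\psi|\le q_n^{-3}$ there, then $(H\circ T_\psi)^*X_P=X_{\la g\ra+P'}$ with
\[
\|P'\|_{s-q_n^{-2},\,r'-\Delta}\le e^{-\Delta q_{n+1}}+\exp(-\ve^{-\nu})\qquad(0\le\Delta<r').
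\]
\end{Lemma}
\begin{proof}
We have $|\hat g(k)|\le2\ve e^{-|k|(r'+q_n^{-2}/2)}$. With \eqref{div} this gives $|\psi|+|\nabla\psi|\le Cq_{n+1}q_n^6\ve$. The function $P'$ is the sum of $R\circ T_\psi$ and of the modes $|k|\ge q_{n+1}$ of $g$. These modes contribute at most $Cq_n^4\ve e^{-\Delta q_{n+1}}$.
\end{proof}

\subsection{Iteration and convergence}

\begin{proof}[Proof of Theorems \ref{smooth}(a) and \ref{analytic}(a)]
Assume $\cR(\alpha)<\infty$ and fix a large $n_0$. For $n\ge n_0$ put
\[
K_n=8D+\sum_{n_0\le j<n}\frac{\cR_j-\cR_{j+1}}{\cR_j},\qquad \Delta_n=K_n(\cR_n-\cR_{n+1}),\qquad r_n=\sum_{j\ge n}\Delta_j .
\]
Since $\cR_n\to0$, we have $K_n\to\infty$. Summation by parts gives $r_n\le(K_n+1)\cR_n$. So we may assume $r_{n_0}\le r$ and $K_{n+1}+1\le q_n$. Then $q_n+r_{n+1}q_{n+1}\le(q_n+\cR_{n+1}q_{n+1})^2$, and therefore
\begin{equation}\label{epsn}
\ve_n:=e^{-q_n\Delta_n/4}\le(q_n+r_{n+1}q_{n+1})^{-K_n/8}.
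\end{equation}
Let $s_n=s-\sum_{n_0\le j<n}q_j^{-2}\ge s/2$.

Write $\tilde\rho+f=\rho+P_{n_0}$, where $\rho$ is the fibred rotation number. If $\|f\|_{s,r}\le\ve_{n_0}/2$, then
\begin{equation}\label{ind}
\|P_n\|_{s_n,\,r_n-\Delta_n/2}\le\ve_n
\end{equation}
holds for $n=n_0$. Given \eqref{ind}, apply Lemma \ref{step} with $\ve=\ve_n$, $r'=r_{n+1}$ and $\Delta=\Delta_{n+1}/2$, and call the results $H_n,g_n,\psi_n$. Since $\psi_n$ is real, \eqref{epsn} gives $|\im\psi_n|\le2r_{n+1}q_{n+1}\ve_n^{3/4}\le q_n^{-3}$. It also gives $\ve_n^{-\nu}\ge q_{n+1}\Delta_{n+1}$, so that $\|P'\|\le2\ve_{n+1}^2$. The rotation number is still $\rho$, hence $|\la g_n\ra|\le\|P'\|$. Thus $P_{n+1}=\la g_n\ra+P'$ satisfies \eqref{ind}.

Let $\Psi_n=\sum_{n_0\le j<n}\psi_j$ and $\tilde H_n=T_{\Psi_n}\circ H_n\circ T_{\Psi_n}^{-1}$. Then
\[
(\tilde H_{n_0}\circ\dots\circ\tilde H_{n-1})^*X_{P_{n_0}}=X_{\partial_\omega\Psi_n+P_n\circ T_{\Psi_n}^{-1}} .
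\]
We have $|\im\Psi_n|\le s/8$ on the strip of width $r_n$. So $\tilde H_n$ is $\ve_n^{3/4}$-close to the identity on $\W_{s/4,\,r_{n+1}+q_n^{-2}/2}$. As $\ve_n\le q_n^{-K_n/8}$, the Cauchy estimates show that $\sum_n\|\tilde H_n-id\|_{C^j}$ is finite for every $j$, and small for $j=1$. The compositions therefore converge in $C^\infty$ to a diffeomorphism. The limiting field does not depend on $\theta$.

If $\alpha$ is Brjuno, take instead $\Delta_n=8D\ell_n$ and $r_n=r/2+\sum_{j\ge n}\Delta_j$. Then \eqref{epsn} holds with $K_n=8D$. Now both the compositions and the $\Psi_n$ converge on a fixed strip, which gives an analytic linearization.
\end{proof}

\section{Creation of resonant terms}\label{create}

\subsection{Setting}
From now on $\alpha$ is not Brjuno and $\tau=3$. We use three constants, chosen in this order. The absolute constant $b\ge1$ comes from Lemmas \ref{first} and \ref{stat}, in whose proofs the exponents do not depend on the other two. Then $\kappa=1/(1000b)$. Finally $p$ is an integer much larger than $D/\kappa$.

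We fix $\rho\in\bigcup_\gamma DC_\omega(\gamma,3)$ such that, for all large $n$:
\begin{enumerate}
\item[(D1)] $\|(l\rho+j\delta_{n-1})/\delta_n\|_\Z\ge q_n^{-1}(|l|+|j|)^{-3}$ for all integers $j$ and $l\ne0$;
\item[(D2)] no integer $1\le j\le3q_n$ has $\|j\alpha\|_\Z\le q_n^{-1+4\kappa}$ and $\|j\rho\|_\Z\le q_n^{-8\kappa}$.
\end{enumerate}
In a unit interval, (D1) excludes measure $O(1/q_n)$. Only $O(q_n^{4\kappa})$ integers satisfy the first inequality of (D2), so (D2) excludes measure $O(q_n^{-4\kappa})$. By the Borel--Cantelli lemma, almost every $\rho$ qualifies.

Until the end of Proposition \ref{chain} we assume:
\begin{enumerate}
\item[(U)] There are a ball $\cU$ of $\cX_\rho$ and $A\ge1$ with the following property. Each $f\in\cU$ has a real fibred map $H_f$ with $H_f^*X_f=X_{g_f}$, where $g_f=g_f(\vp)$, $\|h_f\|_{C^{p+1}}\le A$ and $A^{-1}\le1+\partial_\theta h_f\le A$.
\end{enumerate}
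Then $\la g_f\ra=0$ and $|\hat g_f(k)|\le C|k|^{-p}$. Constants $C,c>0$ never depend on $f$ or on the levels, and \emph{all levels are assumed large}. Our construction starts at the centre of $\cU$, and its real modifications at level $j$ have size $O(1/q_j)$. Hence all the elements of $\cX_\rho$ that it produces belong to $\cU$.

Let $\psi_{f,n}$ be the primitive of the modes $0<|k|<q_n$ of $g_f$. Define
\begin{gather*}
a_n(f)=\max_{j\ge1}|\hat g_f(jk_n)|\le Cq_n^{-p},\qquad K_{f,n}=H_f\circ T_{\psi_{f,n}},\\
\Lambda_n(f)=1+\osc\partial_{\vp_2}\psi_{f,n}\le Cq_n,\qquad
B_n(W,W')=\la\partial_\theta W\cdot\cG W'\cdot e^{-ik_n\cdot\vp}\ra ,
\end{gather*}
where $\osc=\max-\min$. By Parseval's formula,
\begin{equation}\label{Bbound}
\begin{split}
|B_n(W,W')|&\le C\|W\|_{C^0}\|W'\|_{C^4},\\
|B_n(W,W')-B_n(W',W)|&\le C|\delta_n|\,\|W\|_{C^3}\|W'\|_{C^4}.
\end{split}
\end{equation}

\begin{Definition}
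A \emph{seed} of degree $M$ for $f$ at level $n$ is a pair of complex trigonometric polynomials $v_\pm$ of degree at most $M$, with $\|v_\pm\|_{C^0}\le1$, such that
\[
\la K_{f,n}^*v_\pm\ra=0,\qquad |B_n(K_{f,n}^*v_-,K_{f,n}^*v_+)|\ge q_n^{-7}.
\]
\end{Definition}

We shall use the following form of non-stationary phase.
\begin{enumerate}
\item[(N)] Let $\Phi$ be real, with $e^{i\Phi}$ periodic. Suppose $\|E\|_{C^j}\le C$ and $\|\nabla\Phi\|_{C^j}\le CM^{1+j/2}$ for $j\le p/3$. Then truncating the Fourier series of $Ee^{i\Phi}$ at degree $C'M$ makes an error $O(M^{-p/8})$ in $C^7$.
\end{enumerate}
Indeed, for a frequency $|\xi|\ge C'M$, each integration by parts gains a factor $M^{1/2}/|\xi|$.

\subsection{Seeds just after a large resonant term}
In this subsection $f\in\cU$, $m<n$, $q=q_m$, $\bq=q_{m+1}$ and $a=a_m(f)$. We assume $q_n\le\bq^{1/\kappa}$. Note that $q\le Ca^{-1/p}$. We use the coordinates $x=k_m\cdot\vp$ and $y=k_{m-1}\cdot\vp$, whose frequencies are $\delta=\delta_m$ and $\delta'=\delta_{m-1}$.

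Let $G(x)$ be the sum of the modes $k\in\Z k_m$, $|k|<q_n$, of $g_f$. Then $\|G\|_{C^{10}}\le1$. If $a\ge\bq^{-2}$, the decay of $\hat g_f$ shows that $G$ has a coefficient of modulus $a$. Write $\psi_{f,n}=\psi^0+\psi^1(x)$, where $\psi^1$ is the primitive of $G$. The divisors in $\psi^0$ are controlled by \eqref{div} when $|k|\le\bq/2$. Otherwise their inverses are at most $2q_n\le2(2|k|)^{1/\kappa}$. Hence $\|\psi^0\|_{C^{p/2}}\le Cq$. Put $H=H_f\circ T_{\psi^0}$. Then $H^*X_f=X_{G+O(1/\bq)}$, with an error that depends only on $\vp$.

\begin{Lemma}\label{first}
There is an absolute constant $b_0$ such that $a_m(f)^{b_0}\ln q_{m+1}\le1$ for all $f\in\cU$.
\end{Lemma}
\begin{proof}
Suppose $\ln\bq>a^{-b_0}$, and take $n=m+1$. The range of $G$ has length at least $2a$. Let $l=\lceil1/a\rceil$, and choose $j\in\Z$ with $-\rho-j\delta'/l$ within $a/2$ of the midpoint of this range. Then $|j|\le Cql$. Put $\phi=l\theta+jy$. By Fourier truncation there are real trigonometric polynomials $v_0,v_1$ of degree $a^{-O(1)}$ with
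\[
\|H^*v_0-1\|_{C^1},\ \|H^*v_1-\sin\phi\|_{C^1}\le1/100 .
\]
Let $t=\bq^{-1/4}$. By monotonicity and continuity of the rotation number, $f'=f+t(v_1+cv_0)$ is in $\cX_\rho$ for some $c\in[-2,2]$. If $b_0$ is large, $\|f'-f\|_{s,r}\le\bq^{-1/8}$. Having halved the radius of $\cU$ beforehand, we may apply (U) to $f'$.

Choose $x_0$ with $l(\rho+G(x_0)+tc)+j\delta'=0$. Follow $H^*X_{f'}$ from $x=x_0$, $\phi=\pi$, for time $\bq^{1/2}$. During this time $|x-x_0|\le\bq^{-1/2}$, so $|\dot\phi-lt\sin\phi|\le lt/10$. The orbit therefore stays in $|\phi-\pi|\le\pi/3$. There the $\theta$-derivative of the field is at most $-t/3$, so the fibre is contracted at least by $\exp(-\bq^{1/4}/3)$. But by (U) the $\theta$-derivative of this flow is always at least $A^{-4}$.
\end{proof}

\begin{Lemma}\label{stat}
There is an absolute constant $b\ge b_0$ such that, if $a^{-b}\le2\bq$ and $q_n\le\bq^{1/\kappa}$, then $f$ has a seed of degree $a^{-b}q_n/\bq$ at level $n$.
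\end{Lemma}
\begin{proof}
\emph{Two resonant points.} Write $k_n=Jk_m+J'k_{m-1}$. Then $|J'|=|q_n\delta-q\delta_n|$ and $J\delta=\delta_n-J'\delta'$. So
\[
\frac{q_n}{4\bq}\le|J'|\le\frac{2q_n}{\bq},\qquad \frac{q_n}{16q\bq}\le|J\delta|\le\frac{3q_n}\bq .
\]
There is an interval $I$ of length $a$ on which $|G'|\ge a/2$. Let $l_0=\lceil20a^{-2}q_n/\bq\rceil$. The image under $l_0G$ of the middle half of $I$ has length at least $|J\delta|+1$. Hence there are points $x_\pm$ in this middle half, and an integer $j_0=O(ql_0)$, such that
\begin{equation}\label{statpt}
l_0(\rho+G(x_+))+j_0\delta'=0,\qquad l_0(\rho+G(x_-))+j_0\delta'+J\delta=0 .
\end{equation}
We have $|x_+-x_-|\ge|J\delta|/l_0\ge a^3$. So the intervals $I_\pm\subset I$ of length $a^3/2$ centred at $x_\pm$ are disjoint.

\emph{An upper bound.} Let $V_\pm=\sum V_\pm^{l,j}(x)e^{i(l\theta+jy)}$ be supported in $\{x\in I_\pm\}$. Put $\mathcal Q(V_-,V_+)=B_n(V_-\circ T_{\psi^1},V_+\circ T_{\psi^1})$. Let $\lambda=l\rho+j\delta'$ with $l\ne0$. The periodic solution of $\delta Y'+i\lambda Y=F$ is
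\[
Y(x)=\frac1{\delta(1-e^{-2\pi i\lambda/\delta})}\int_{x-2\pi}^xe^{-i\lambda(x-x')/\delta}F(x')\,dx' .
\]
Lift the intervals so that $I_+<I_-<I_++2\pi$, and put $S=l\psi^1+\lambda x/\delta$. Then
\begin{equation}\label{green}
\mathcal Q=\sum_{l\ne0,\,j}\frac{-il}{2\pi\delta(1-e^{-2\pi i\lambda/\delta})}
\int_{I_+}V_+^{l,j}e^{iS}dx\int_{I_-}V_-^{-l,J'-j}e^{-i(S+Jx)}dx .
\end{equation}
On $I_\pm$ we have $|S''|\ge|l|a/(2|\delta|)$. By van der Corput's lemma \cite[Ch.~VIII]{St}, each integral is at most $C(|\delta|/(|l|a))^{1/2}$ times the $C^1$ norm of its amplitude. The factors $\delta$ cancel, and (D1) gives
\begin{equation}\label{vdc}
|\mathcal Q(V_-,V_+)|\le a^{-2}\|V_-\|_{C^7}\|V_+\|_{C^7},
\end{equation}
with norms taken in the variables $(\theta,x,y)$.

\emph{A lower bound.} Let $\chi_\pm(x)\ge0$ be rescaled copies of a Gevrey-2 bump function, supported in $I_\pm$, with $\chi_\pm(x_\pm)=1$. Put $e_+=e^{i(l_0\theta+j_0y)}$ and $e_-=e^{i(-l_0\theta+(J'-j_0)y)}$. For $V_\pm=\chi_\pm e_\pm$ the sum \eqref{green} has one term. By \eqref{statpt}, its phases are stationary at $x_\pm$. Let $L=l_0/|\delta|\ge\bq$. By stationary phase, the two integrals have modulus
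\[
\big(2\pi/(L|G'(x_\pm)|)\big)^{1/2}+O(a^{-O(1)}/L),
\]
which is at least $L^{-1/2}$ if $b$ is large. So $|\mathcal Q(\chi_-e_-,\chi_+e_+)|\ge1/(4\pi)$.

\emph{Approximation.} Apply (N) to $H_*e_\pm$ with $M=q^2l_0$. We get bounded trigonometric polynomials $w_\pm$ of degree $Cq^2l_0$ with $\|H^*w_\pm-e_\pm\|_{C^7}\le l_0^{-100}$. Subtract constants of size $O(l_0^{-100})$ from $w_\pm$ so that $V_\pm=\chi_\pm H^*w_\pm$ have zero mean. We have $\|H^*1\|_{C^7}\le l_0$, $\|\chi_\pm\|_{C^7}\le l_0^{11}$ and $\|e_\pm\|_{C^7}\le l_0^{14}$. So \eqref{vdc} gives $|\mathcal Q(V_-,V_+)|\ge1/13$.

Let $\tilde\chi_\pm$ be the truncation of $\chi_\pm$ at order $a^{-3}(\ln q_n)^3$ in $x$, and put $v_\pm=\tilde\chi_\pm w_\pm$. In $C^4$, the difference $K_{f,n}^*v_\pm-V_\pm\circ T_{\psi^1}$ is smaller than any power of $1/q_n$. Correct the means by constants once more, and normalize. By \eqref{Bbound} this gives a seed. Lemma \ref{first} gives $\ln q_n\le\kappa^{-1}a^{-b_0}$, so the degree is $a^{-O(1)}q_n/\bq$.
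\end{proof}

\subsection{Seeds at an arbitrary level}
The next lemma allows a complex $\psi$, which is needed in Section \ref{accum}.

\begin{Lemma}\label{packet}
Let $q=q_n$, and let $l$ be an integer with $q^{12\kappa}\le l\le q$. Put $M=l+q^{1-2\kappa}$. Let $\psi:\T^2\to\mathbb C$ satisfy $l\|D^j\psi\|_{C^0}\le Cq^{1+j\kappa}$ for $1\le j\le p/2$. Suppose that $\im\psi$ is minimal at $\vp_+$ and maximal at $\vp_-$, and that
\[
|\partial_\omega\psi(\vp_+)|\le C,\qquad |l\nabla\psi(\vp_+)-l\nabla\psi(\vp_-)-k_n|\le CM .
\]
Then there are $(l_\pm,k_\pm)\in\Z^3$, with $|l_\pm|\le q^{10\kappa}$ and $|k_\pm|\le C'M$, such that the functions
\begin{equation}\label{waves}
U_\pm=\exp i\big(\pm l(\theta+\psi)+l_\pm\theta+k_\pm\cdot\vp\big)
\end{equation}
satisfy $|B_n(U_-,U_+)|\ge q^{-6}\|U_-\|_{C^0}\|U_+\|_{C^0}$.
\end{Lemma}
\begin{proof}
The vectors $\nabla\psi(\vp_\pm)$ are real. Choose $k\in\Z^2$ with $k=l\nabla\psi(\vp_+)+O(l)$ and $|l\rho+k\cdot\omega|\le1$. Put
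\[
\xi_+=(l,k),\quad \xi_-=(-l,k_n-k),\quad \Omega=(\rho,\omega),\quad w=q^{-1+4\kappa},\quad w'=q^{-8\kappa}.
\]
Let $\chi\ge0$ be a fixed bump function, rescaled to the box $|\theta|\le w'$, $|\vp-\vp_+|\le w$. Put $Z_+=\chi e^{i\xi_+\cdot z}$ and $Y=\partial_\theta\cG Z_+$, so that $X_0Y=\partial_\theta Z_+$. The function $\Xi(T)=\la\overline{Z_+}\,Y(\cdot+T\Omega)\ra$ satisfies
\[
\Xi'(T)=e^{iT\xi_+\cdot\Omega}\big\la\chi\cdot(il\chi+\partial_\theta\chi)(\cdot+T\Omega)\big\ra .
\]
By (D2) this vanishes for $2w<|T|\le4\pi q$. Since $lw'\gg1$, its integral over $|T|\le2w$ has modulus at least $clw^3w'\ge2q^{-3}$.

Any $q$ consecutive multiples of $\alpha$ are $2/q$-dense modulo $1$. So each of the intervals $[1,4\pi q]$ and $[-4\pi q,-1]$ contains a time $T$ with $\vp_++T\omega=\vp_-+O(1/q)$ in $\T^2$. For one of these two times, $|\Xi(T)|\ge q^{-3}$. With $Z_-=\chi(\cdot-T\Omega)e^{i\xi_-\cdot z}$, this reads $|B_n(Z_-,Z_+)|\ge q^{-3}$.

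Let $k^0_+$ and $k^0_-$ be integer vectors nearest to $k-l\nabla\psi(\vp_+)$ and $k_n-k+l\nabla\psi(\vp_-)$. Both are $O(M)$. The functions
\[
U^0_\pm=\exp i\big(\pm l(\theta+\psi-\psi(\vp_\pm))+k^0_\pm\cdot\vp\big)
\]
have supremum $1$. The quotient $Z_\pm/U^0_\pm$ is a translate of $\chi$ times an exponential. On its support, the exponent has bounded real part and gradient $O(q^{6\kappa})$. Its derivatives of order $j\ge2$ are $O(q^{1+j\kappa})$. Hence the quotient obeys the same derivative bounds as $\chi$, up to order $p/2$.

Keep only the Fourier modes $(l',k')$ of the quotient with $|l'|\le q^{10\kappa}$ and $|k'|\le q^{1-2\kappa}$. The error is $O(q^{-100})$ in $C^4$, which is negligible by \eqref{Bbound}. Each coefficient is $O(w^2w')$, so the moduli of the retained ones add up to at most $q$. By bilinearity, one pair of modes gives the claim.
\end{proof}

For $a=a_m(f)\ge1/(q_mq_{m+1})$, define
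\begin{equation}\label{varrho}
\varrho_m(f)=\min\Big\{\frac1{a\,q_mq_{m+1}}+q_{m+1}^{-2\kappa},\ \frac{a^{-b}}{q_{m+1}}\Big\}.
\end{equation}
By Lemma \ref{first}, $\varrho_m(f)\ge(\ln q_{m+1})/q_{m+1}$.

\begin{Proposition}\label{seeds}
There is $C_*\ge1$ such that, for all $f\in\cU$:
\begin{enumerate}
\item[(i)] $f$ has a seed of degree $C_*q_n\max(1/\Lambda_n(f),q_n^{-2\kappa})$ at each level $n$;
\item[(ii)] if $a_m(f)\ge1/(q_mq_{m+1})$, then $f$ has a seed of degree $C_*\varrho_m(f)q_n$ at each level $n>m$.
\end{enumerate}
\end{Proposition}
\begin{proof}
(i) Write $q=q_n$, $\Lambda=\Lambda_n(f)$ and $\psi=\psi_{f,n}$.

Suppose first that $\Lambda\le q^{1-16\kappa}$. As $\partial_\omega\psi$ is bounded, $\nabla\psi=(-\alpha,1)\partial_{\vp_2}\psi+O(1)=O(\Lambda)$. Also $\|\psi\|_{C^{p-3}}\le Cq$. By interpolation, $\|D^j\psi\|_{C^0}\le C\Lambda q^{(j-1)\kappa}$ for $1\le j\le p/2$. Since $k_n=q(-\alpha,1)+O(1)$, Lemma \ref{packet} applies with $l=\lfloor q/\Lambda\rfloor$, and with $\vp_+,\vp_-$ a maximum and a minimum point of $\partial_{\vp_2}\psi$. The functions $U_\pm$ have zero mean, and
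\[
(K_{f,n})_*U_\pm=(H_f)_*\exp i\big(\pm l\theta+l_\pm(\theta-\psi)+k_\pm\cdot\vp\big).
\]
These satisfy the hypotheses of (N) with $M=l+q^{1-2\kappa}$. Truncating, correcting the means by constants and normalizing gives a seed of degree $CM$.

Suppose now that $\Lambda>q^{1-16\kappa}$. Then some $0<|k|<q$ has $|k|^4|\hat g_f(k)|\ge cq^{1-16\kappa}|k\cdot\omega|$. By \eqref{div} and the decay of $\hat g_f$,
\[
|k|\le q^\kappa,\qquad |\hat g_f(k)|\ge q^{-21\kappa},\qquad |k\cdot\omega|\le Cq^{-1+16\kappa}.
\]
Take $m<n$ with $q_m\le2|k|<q_{m+1}$. By \eqref{div}, $k\in\Z k_m$. So $a_m(f)\ge q^{-21\kappa}$ and $q_{m+1}\ge cq^{1-16\kappa}$. Lemma \ref{stat} now gives a seed of degree $q^{1/2}$.

(ii) The Fourier coefficients of $\partial_{\vp_2}\psi$ show that $\Lambda\ge a_m(f)q_mq_{m+1}$. Thus (i) gives the bound corresponding to the first entry in \eqref{varrho}. It also gives the second when $q_n>q_{m+1}^{1/\kappa}$. Otherwise the second entry is given by Lemma \ref{stat}, unless it exceeds $2$, in which case it is not the minimum.
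\end{proof}

\subsection{From a seed to a resonant term}\label{kicksec}
Call a function $u$ \emph{admissible} on a strip if $|u|\le4A$ and $\re u\ge1/(4A)$ there. We use $u$ as a counterterm, in the manner of \cite{Ar}. In Proposition \ref{NF}, let $\|P\|<\ve/(100A^2)$. By Rouch\'e's theorem there is a unique $c=c(P)$, with $|c|<\ve/(8A)$, such that the function $g$ attached to $P+cu$ has zero mean. Denote this function by $\bg(P)$. Both $c$ and $\bg$ are holomorphic in $(P,u)$ and preserve reality. If $u=H^*1$, adding $cu$ amounts to adding the constant $c$ in the original coordinates.

In the rest of this subsection $q=q_n$, $\ve=q^{-D}$, and $\|\cdot\|$ is the norm on $\W_{q^{-3}}$. A pair $W_\pm$ is \emph{interacting} at level $n$ if
\[
|\la W_\pm\ra|\le\ve\|W_\pm\|,\qquad |B_n(W_-,W_+)|\ge q^{-8}\|W_-\|\|W_+\|>0 .
\]
This property is unchanged when each function is multiplied by a nonzero constant.

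\begin{Lemma}\label{kick}
Let $q_{n+1}\ge q^D$ and $\|P\|\le\ve^2$. Let $u$ be admissible, with $|\hat u(0,k_n)|\le\ve$. Let $W_\pm=W_\pm'+iW_\pm''$ be interacting, where $\|W'_\pm\|,\|W''_\pm\|\le1$. Assume that $B=B_n(W_-,W_+)$ has $|B|\ge\exp(-q^{3/2})$. Then some combination $W$ of the four functions $W'_\pm,W''_\pm$, with real coefficients of modulus at most $\ve^2$, satisfies $|\widehat{\bg(P+W)}(k_n)|\ge\ve^5|B|$.
\end{Lemma}
\begin{proof}
Put $F(V)=\widehat{\bg(V)}(k_n)$ and $\tilde V=V-u\la V\ra/\la u\ra$. On the ball $\|V\|<\ve/(100A^2)$, Proposition \ref{NF} gives
\begin{gather*}
c(V)=-\la V\ra/\la u\ra+O(\ve^{9/5}),\\
F(V)=\hat V(0,k_n)+c(V)\hat u(0,k_n)+B_n(\tilde V,\tilde V)+O(\ve^{5/2}).
\end{gather*}
By the Cauchy estimates and \eqref{Bbound},
\[
F''(P)(W_-,W_+)=2B+O(\ve^{1/2})\|W_-\|\|W_+\| ,
\]
which has modulus at least $|B|$. By polarization, $|F''(P)(V,V)|\ge|B|/8$ for some half-sum or half-difference $V$ of two of the four functions.

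The function $\Phi(\zeta)=F(P+\zeta\ve^2V)$ is holomorphic and bounded by $1$ for $|\zeta|\le2$. Apply Markov's inequality on $[-1,1]$ to its Taylor polynomial of degree $q^2$. This gives
\[
\ve^4|B|/8\le|\Phi''(0)|\le q^8\big(\max_{[-1,1]}|\Phi|+2^{-q^2}\big),
\]
and the claim follows.
\end{proof}

\begin{Lemma}\label{compare}
Let $f$ and $H$ be real, with $H^*1$ admissible on $\T^3$. Suppose $H^*X_f=X_{g+R}$, where $g=g(\vp)$, $\la g\ra=0$ and $|R|\le e^{-q^2}$. Then $f'=f+c\in\cX_\rho$ for some constant $|c|\le4Ae^{-q^2}$. If $f'\in\cU$, then
\[
|\hat g_{f'}(k)|\ge|\hat g(k)|-C\|DH\|_{C^0}\frac{|k\cdot\omega|}{|k|}-Ce^{-q^2}\qquad(k\neq0).
\]
The same holds if $H$ is a fibred map composed with a real translation in $\vp$.
\end{Lemma}
\begin{proof}
The constant $c$ exists by monotonicity and continuity. Let $H_{f'}^{-1}\circ H=(\theta+h,\vp)$. By \eqref{pull}, $(1+\partial_\theta h)(g+R+cH^*1)=g_{f'}-X_0h$. Averaging in $\theta$ gives $g_{f'}=g+\partial_\omega[h]+O(e^{-q^2})$, and $\|\nabla h\|_{C^0}\le C\|DH\|_{C^0}$. A real translation does not change the moduli of Fourier coefficients.
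\end{proof}

\begin{Lemma}\label{approx}
Let $f\in\cU$, $\Lambda=\Lambda_n(f)$ and $d=q^{-2\kappa}/\Lambda$. There is a real fibred map $\tilde K$ such that $\tilde K^{\pm1}$ are holomorphic, with derivatives $O(\Lambda)$, on $\W_d$. On this strip $\tilde K^*X_f=X_P$ with $|P|\le\ve^2$, and $u=\tilde K^*1$ satisfies $|u|\le2A$, $\re u\ge1/(2A)$ and $|\hat u(0,k_n)|\le\ve$. Every seed of degree $q^{5/4}$ at level $n$ is pulled back by $\tilde K$ to an interacting pair with $|B_n|\ge q^{-7}/2$.
\end{Lemma}
\begin{proof}
Truncate $h_f$, $g_f$ and $\psi_{f,n}$ at degree $L=q^\kappa$, obtaining $\tilde H,\tilde g,\tilde\psi$. Put $\tilde K=\tilde H\circ T_{\tilde\psi}$. On $\W_{1/L}$, the map $\tilde H$ is bounded in $C^2$, and $|\nabla\tilde\psi|\le C\Lambda$ by Bernstein's inequality. The difference $\tilde H^*X_f-X_{\tilde g}$ is bounded on this strip and is $O(L^{4-p})$ on $\T^3$. By the three lines theorem it is $O(L^{-p/3})$ on $\W_{1/(2L)}$. The maps $T_{\tilde\psi}^{\pm1}$ send $\W_d$ into $\W_{C/L^2}$, and $[u]=[\tilde H^*1]$ is bounded on $\W_{1/L}$. This proves the assertions on $\tilde K$, $P$ and $u$.

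For a seed we have $\|\tilde K^*v_\pm\|\le C$ and $\|\tilde K^*v_\pm-K_{f,n}^*v_\pm\|_{C^4}\le\ve^2$. By \eqref{Bbound}, $|B_n|\ge q^{-7}/2$ and hence $\|\tilde K^*v_\pm\|\ge q^{-20}$. So the pair is interacting.
\end{proof}

\begin{Proposition}\label{direct}
There is $C_0$ with the following property. Let $f\in\cU$ have a seed of degree $M$ at level $n$, where $\ln q_n\le M\le q_n^{5/4}$ and $\ln q_{n+1}\ge C_0M$. Then some $f'\in\cX_\rho$ with $\|f'-f\|_{s,r}\le1/q_n$ has $a_n(f')\ge e^{-C_0M/2}\ge q_{n+1}^{-1/2}$.
\end{Proposition}
\begin{proof}
Multiply the seed by $e^{-CM}$. Its real and imaginary parts then have norm at most $1$ on $\W_{s,r}$, and so do their pull-backs by $\tilde K$ on $\W_{q^{-3}}$. Lemmas \ref{approx} and \ref{kick} give a real perturbation of $f$ of size $O(\ve)$ with $|\hat\bg(k_n)|\ge e^{-C'M}$. Lemma \ref{compare} gives $a_n(f')\ge e^{-C'M}-C/q_{n+1}-Ce^{-q^2}$. Take $C_0=\max(4C',D)$.
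\end{proof}

\section{Accumulation along the Brjuno sum}\label{accum}

Call $m$ a \emph{Liouville level} if $\ell_m\ge q_m^{-\kappa}$. There are infinitely many, because $\alpha$ is not Brjuno.

In this section all objects depend holomorphically on a parameter $t$ in a horizontal strip. A family is \emph{real} if it is real for real $t$. Changes of variables may include a translation in $\vp$ depending on $t$. They all start from a map $\tilde K$ of Lemma \ref{approx}. The later factors, boundedly many at each level $j$, have $\theta$-derivative $1+O(1/q_j)$. Hence \emph{$H^*1$ stays admissible throughout}.

\subsection{Approximation in the original coordinates}
We say that $H$ has \emph{cost} $\Gamma$ on a strip $\W$ if the following holds. For all $\xi\in\Z^3$ and $M\ge|\xi|+1$ there is $v$, holomorphic in $t$, with
\[
\|v\|_{s,r}\le e^{\Gamma M},\qquad |H^*v-e^{i\xi\cdot z}|\le e^{-M}\ \text{ on }\W .
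\]
The identity has bounded cost.

\begin{Lemma}\label{cost}
Let $H$ have cost $\Gamma$ on $\W$. Let $G$ map a strip $\W'$ into $\W\cap(z_0+\W_{s',r'})$, where $|\im z_0|\le1$. Suppose that $G^{-1}$ extends to $z_0+\W_{s'+d,r'+d}$ for some $d\le1$. Suppose that there its imaginary part is bounded, and its $\theta$-derivative is bounded away from $0$ and $\infty$. Then $H\circ G$ has cost $C\Gamma/d^2$ on $\W'$.
\end{Lemma}
\begin{proof}
The function $G_*e^{i\xi\cdot z}$ is bounded by $e^{CM}$ on the larger strip. Truncate it at degree $L=C'M/d^2$. The error on $G(\W')$ is at most $Cd^{-3}e^{CM-dL/2}$, and the moduli of the retained coefficients add up to at most $e^{2L}$. Now approximate each retained exponential, using the cost of $H$ with $4L$ in place of $M$.
\end{proof}

\subsection{Active families}
At a Liouville level $m$ we write
\[
q=q_m,\quad\bq=q_{m+1},\quad Q=|k_m|,\quad\sigma=q^{-10\kappa},\quad\eta=q^{-2\kappa},\quad\ve=q^{-D}.
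\]

\begin{Definition}
A real family $f_t$ on $\W_{s,r}$, defined for $|\im t|<1+\eta$, is \emph{active at level $m$ with slope $\beta>0$} if there are a real family $H_t:\W_{10\sigma}\to\W_{s,r}$ and families $v_{\pm,t}$ on $\W_{s,r}$ such that:
\begin{enumerate}
\item[(F1)] on $\W_{10\sigma}$, $H_t^*X_{f_t}=X_{P_t}$ with $|P_t|\le\ve^2$, the functions $W_\pm=H_t^*v_{\pm,t}$ are bounded by $1$, and $H_t$ has cost $1/\sigma$;
\item[(F2)] at $t=i$ the pair $W_\pm$ is interacting, and $|B_m(W_-,W_+)|\ge e^{-\beta\eta Q}$;
\item[(F3)] for real $t$, $\|v_{\pm,t}\|_{s,r}\le1$ and $\|DH_t\|_{C^0}\le1/\sigma$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{start}
Let $f\in\cU$ have $\Lambda_m(f)\le q^{2\kappa}$ and a seed of degree $M$ at level $m$, where $1\le M=O(q)$. Then the constant family $f$ is active with slope $CM/q+\eta$.
\end{Lemma}
\begin{proof}
Take $H_t=\tilde K$ from Lemma \ref{approx}. It maps $\W_{10\sigma}$ into $\W_{Cq^{-8\kappa}}$. By Lemma \ref{cost} its cost is $Cq^{8\kappa}\le1/\sigma$. The pull-backs of the seed are bounded by $\exp(Cq^{1-8\kappa})$ on $\W_{10\sigma}$. Multiply the seed by $\exp\big(-iC'M(t-i(1+\eta))-q^{1-5\kappa}\big)$, with $C'=s+r$. This gives (F1) and (F3). It also gives (F2), since $q^{1-5\kappa}=o(\eta^2Q)$.
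\end{proof}

\begin{Proposition}\label{cascade}
Let $f_t$ be active at the Liouville level $m$ with slope $\beta$, where $\beta,\ell_m=O(1)$. Then one of the following holds.
\begin{enumerate}
\item[(i)] Within $1/q$ of some $f_t$, $t\in\R$, there is $f'\in\cX_\rho$ with $a_m(f')\ge q^{-1/2}/\bq$.
\item[(ii)] We have $\beta>\ell_m/4$, and there is an active family with slope $\beta-\ell_m/4$ at the next Liouville level $n$. Each of its real members is within $1/q$ of some $f_t$, $t\in\R$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Write $Q',\sigma',\eta'$ for the quantities at level $n$. Since $q_n\ge\bq\ge\exp(q^{1-\kappa})$, every fixed power of $q$ is $q_n^{o(1)}$.

\emph{Step 1: the resonant term at level $m$.} Using the involution $v_t(z)\mapsto\overline{v_{\bar t}(\bar z)}$, write $v_\pm=v'_\pm+iv''_\pm$ with real families that satisfy the same upper bounds. Apply Lemma \ref{kick} at $t=i$ with $u=H^*1$. Its hypothesis on $\hat u$ holds because $u$ is bounded on $\W_{10\sigma}$. Add the resulting combination of $v'_\pm,v''_\pm$ to $f_t$ for all $t$, and then add the counterterm. Real members move by $O(\ve)$. Proposition \ref{NF} on $\W_{10\sigma}$ gives a real family $\bg_t$ of zero mean with
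\[
|\hat\bg_i(k_m)|\ge e^{-\beta_1\eta Q},\qquad\beta_1=\beta+\eta .
\]

Remove the modes $|k|\le\bq/2$, $k\notin\Z k_m$. By \eqref{div} their primitive is $O(\ve^{1/2})$ on $\W_{8\sigma}$. The modes $|k|>\bq/2$ contribute $O(e^{-\sigma\bq})$ on $\W_{2\sigma}$. We obtain a change of variables $H^1_t$, of cost $C\sigma^{-3}$ on $\W_{2\sigma}$. On this strip it transforms the perturbation into $\partial_\omega(\psi_t(k_m\cdot\vp))+R_t$, where $|R_t|\le e^{-q^2}$ and
\[
\psi_t(x)=\sum_{0<|j|Q\le\bq/2}\psi_{t,j}e^{ijx},\qquad\psi_{t,j}=\frac{\hat\bg_t(jk_m)}{ij\delta_m}.
\]

\emph{Step 2: a domain on which $\psi$ is small.} Put $Y=\sigma Q$ and
\[
N(\lambda,y)=\max_{j\ge1}\ \sup_{|\im t|\le\lambda}|\psi_{t,j}|e^{jy}.
\]
By the three lines theorem, $\ln N$ is convex and nondecreasing in each variable. For $0\le y\le2Y$ and $\lambda<1+\eta$ we have $N\le|\delta_m|^{-1}$, while $N(1,y)\ge|\delta_m|^{-1}e^{-\beta_1\eta Q}$. Hence on $[0,1]\times[0,3Y/2]$,
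\begin{equation}\label{slopes}
\begin{gathered}
0\le\partial_\lambda\ln N\le\beta_1Q,\qquad1\le\partial_y\ln N\le C/\sigma,\\
N(\lambda,0)\ge\bq\,e^{-\beta_1Q(1+\eta-\lambda)} .
\end{gathered}
\end{equation}
By reality, $|\psi_{t,-j}|=|\psi_{\bar t,j}|$. As $\bq\le e^{Cq}$, the harmonics $|j|>C/\sigma$ are negligible for $|\im x|\le3Y/2$. Thus
\begin{equation}\label{supN}
|\psi_t(x)|+\sigma|\psi_t'(x)|\le C\sigma^{-1}N(|\im t|,|\im x|)+e^{-q}.
\end{equation}

Suppose $N(0,0)\ge\sigma^5$. Then $|\hat\bg_t(jk_m)|\ge\sigma^5|\delta_m|/2$ for some real $t$ and some $j$. The error in Lemma \ref{compare} is $O(|\delta_m|/(\sigma q))$ by (F3). So (i) holds.

From now on $N(0,0)<\sigma^5$. By \eqref{slopes}, $N(1,Y)>1$. Move from $(0,0)$ to $(0,Y)$ and then towards $(1,Y)$. Stop at the first point $(\lambda,y_0)$ where $N=\sigma^3$. Since $N(\lambda,0)\le1$, \eqref{slopes} gives
\begin{equation}\label{gain}
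\beta_1(1-\lambda)\ge\ell_m/3 .
\end{equation}
Put $y_1=\max(0,y_0-\ln q)$. If $y_1=0$ then $\lambda=0$, and otherwise $N(\lambda,y_1)\le\sigma^3/q$. In both cases $N(\lambda,y_1)\le\sigma^5$. By \eqref{slopes} and \eqref{supN},
\begin{equation}\label{psismall}
|\psi_t|\le C\sigma^2,\quad|\psi'_t|\le C\sigma\qquad\text{for }|\im t|\le\lambda+q^{-2},\ |\im x|\le y_0+q^{-1/2}.
\end{equation}

\emph{Step 3: the oscillation of $\im\psi$.} Define
\[
\mathcal O(a,y)=\sup_{\im t=a}\ \osc_{x\in\R}\ \im\psi_t(x-iy).
\]
This function is convex, by the three lines theorem applied to the bounded pluriharmonic function $\im(\psi_t(x)-\psi_t(x'))$. The $j$-th Fourier coefficient of $\im\psi_t(\cdot-iy)$ is $(\psi_{t,j}e^{jy}-\overline{\psi_{t,-j}}e^{-jy})/2i$. Hence $\mathcal O(a_0,y_0)\ge\sigma^3/3$ for one of $a_0=\pm\lambda$.

Maximize $\mathcal O-q^5\big((a-a_0)^2+(y-y_0)^2\big)$ on the disc of radius $q^{-2}$ about $(a_0,y_0)$. Since $0\le\mathcal O\le1$ there, the maximum is attained at a point $(a_*,y_*)$ within $q^{-5/2}$ of the centre. Also $\mathcal O_*=\mathcal O(a_*,y_*)\ge\sigma^3/3$. At this point a paraboloid touches the convex function $\mathcal O$ from above. So $\mathcal O$ has a gradient $(\mu_1,\mu_2)$ there. We claim that
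\begin{equation}\label{grad}
\sigma^4\le\mu_2\le1,\qquad a_*\mu_1\le(\lambda\beta_1+\eta)Q\mu_2 .
\end{equation}

By \eqref{psismall}, $|\mu_2|\le1$. By \eqref{supN}, $\mathcal O(a_*,y_1)\le C\sigma^4$, so convexity gives $\mu_2(y_*-y_1)\ge\sigma^3/4$. As $-q^{-5/2}\le y_*-y_1\le2\ln q$, the first part of \eqref{grad} follows.

If $\lambda=0$, then $|a_*|\le q^{-5/2}$ and $|\mu_1|\le2q^2$, which gives the second part. If $\lambda>0$, then $y_0=Y$. Consider the point
\[
\big(a_*(1+\sigma^2),\ y_*-(\lambda\beta_1+\eta)Q\sigma^2\big).
\]
By \eqref{gain}, the bounds \eqref{slopes} apply, and the corresponding value of $N$ is at most $Ce^{-\eta Q\sigma^2}$. So $\mathcal O<\mathcal O_*$ at this point, and convexity again gives the second part.

Using the paraboloid, \eqref{grad} and $y_*\le\eta Q$, we obtain
\begin{equation}\label{Oplus}
\mathcal O_+:=\mathcal O\big((1+\eta')(a_*,y_*)\big)\le\mathcal O_*+\eta'(\lambda\beta_1+2\eta)Q\mu_2+q^8\eta'^2 .
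\end{equation}
Choose $t_*$ with $\im t_*=a_*$ at which the supremum $\mathcal O_*$ is nearly attained. Let $x_+$ and $x_-$ be a minimum and a maximum point of $\im\psi_{t_*}(\cdot-iy_*)$. The function $y\mapsto\im(\psi_{t_*}(x_--iy)-\psi_{t_*}(x_+-iy))$ lies below $\mathcal O(a_*,\cdot)$ and nearly touches it at $y_*$. Its second derivative is bounded independently of $t_*$. So we can choose $t_*$ such that the oscillation is at least $\mathcal O_*-q_n^{-2}$ and
\begin{equation}\label{match}
|\psi'_{t_*}(x_+-iy_*)-\psi'_{t_*}(x_--iy_*)-\mu_2|\le q_n^{-2}.
\end{equation}

\emph{Step 4: normal form up to level $n$.} For $|\im t|<1+2\eta'$ put
\[
S_t(z)=\big(\theta,\ \vp+ty_*Q^{-1}(1,-1)\big),\qquad
\tilde\psi_t(\vp)=\psi_{\re t_*+a_*t}(k_m\cdot\vp-ty_*).
\]
Replace the parameter of $f$ and $H^1$ by $\re t_*+a_*t$ as well. All these families are real. By \eqref{psismall}, $S_t\circ T_{\tilde\psi_t}$ maps $\W_{\sigma,q^{-3/2}/4}$ into $\W_{2\sigma}$. It reduces the perturbation to size $e^{-q^2}\le\bq^{-2D}$.

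Apply Lemma \ref{step} at the levels $j=m,\dots,n-1$, with $q_{j+1}^{-D}$ in the role of $\ve$ and with $\Delta=3Dq_{j+1}^{-\kappa}$. Before each step add the counterterm, so that $\la g\ra=0$. After step $j$ the perturbation is at most $2\exp(-3Dq_{j+1}^{1-\kappa})$. If $j+1<n$, this is at most $q_{j+2}^{-2D}$, because $j+1$ is not a Liouville level. So the process continues, and it ends with a perturbation of size at most $q_n^{-2D}$.

The total loss of width is $O(q^{-2})$. The composition $G_t$ of these steps is $O(1/\bq)$-close to the identity in $C^1$ on $\W_{\sigma/2,2q^{-2}}$. Put
\[
H'_t=H^1_t\circ S_t\circ T_{\tilde\psi_t}\circ G_t .
\]
By Lemma \ref{cost}, $H'_t$ has cost $Cq^4\sigma^{-3}\le1/\sigma'$ on $\W_{10\sigma'}$. For real $t$ we have $\|DH_t'\|_{C^0}\le Cq/\sigma\le1/\sigma'$. It remains to construct the new $v_\pm$.

\emph{Step 5: two waves.} Let $l=\lfloor q_n/(q\mu_2)\rfloor$, so that $q_n/(2q)\le l\le q_n/(q\sigma^4)$. We have $k_n=(q_n/q)k_m+O(q_n/\bq)$. By \eqref{match}, Lemma \ref{packet} applies to $\tilde\psi_i$, with $|k_\pm|\le Cl$. Keep the resulting $l_\pm,k_\pm$, and define $U_{\pm,t}$ for all $t$ by \eqref{waves} with $\psi=\tilde\psi_t$.

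Put $M_0=q_nq^{-6}$ and $M_1=q_nq^{-1/2}$. The factor $e^{\pm il\tilde\psi}$ disappears on pushing forward:
\[
(T_{\tilde\psi}\circ G)_*U_\pm=e^{i(\pm l\theta+k_\pm\cdot\vp)}E_\pm,\qquad e^{-M_0}\le|E_\pm|\le e^{M_0}\ \text{ on }\W_{\sigma/4,2q^{-2}} .
\]
Here we used $l/\bq+|l_\pm|=o(M_0)$. Truncate $E_\pm$ at degree $q^4M_0\le l$. The error is at most $e^{-3M_0}$ on $\W_{\sigma/8,q^{-2}}$. We now have trigonometric polynomials of degree $O(l)$. After the translation $S_t$ their coefficients are at most $e^{Cl}$. Approximate each term using the cost of $H^1$, with $M=C'l$. We get families $\tilde v_\pm$ with
\[
H'^*\tilde v_\pm=U_\pm\big(1+O(e^{-M_0})\big)\ \text{ on }\W_{10\sigma'},\qquad\|\tilde v_\pm\|_{s,r}\le e^{C\sigma^{-3}l}\le e^{M_1/2}.
\]
Since $\la U_\pm\ra=0$, the pair $H'^*\tilde v_\pm$ is interacting at $t=i$.

\emph{Step 6: normalization.} Consider the bounded function $-\min_{\T^2}\im\tilde\psi_t$ on the line $\im t=1+\eta'$. Let $\phi(t)$ be holomorphic below this line, with real part the Poisson integral of that function. Put
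\begin{gather*}
E(t)=\exp\big(-iM_1(t-i(1+\eta'))-q_n^{1-5\kappa}\big),\\
v_+=Ee^{-l\phi}\tilde v_+,\qquad v_-=Ee^{l(\phi-\mathcal O_+)}\tilde v_- .
\end{gather*}
For real $t$, $\|v_\pm\|_{s,r}\le e^{-M_1/2+Cl}\le1$. This is (F3).

On the line $\im t=1+\eta'$, the functions $e^{-l\phi}U_+$ and $e^{l(\phi-\mathcal O_+)}U_-$ have modulus at most $1$ on $\T^3$. Hence they have modulus at most $\exp(q_n^{1-9\kappa})$ on $\W_{10\sigma'}$. On the line $\im t=-1-\eta'$ they are at most $e^{Cl}$, while $|E|\le e^{-2M_1}$. By the maximum principle $|H'^*v_\pm|\le1$, which completes (F1).

At $t=i$, Lemma \ref{packet} gives
\[
-\ln|B_n(H'^*v_-,H'^*v_+)|\le l(\mathcal O_+-\mathcal O_*)+2M_1\eta'+3q_n^{1-5\kappa}.
\]
We have $lQ\mu_2\le q_nQ/q\le(1+1/q)Q'$. So by \eqref{Oplus} the right side is at most $(\lambda\beta_1+3\eta)\eta'Q'$. Finally, \eqref{gain} and $\eta=o(\ell_m)$ give $\lambda\beta_1+3\eta\le\beta-\ell_m/4$. This proves (F2), and hence (ii).
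\end{proof}

\section{Proof of Theorems \ref{smooth}(b) and \ref{analytic}(b)}

\subsection{A sequence of large resonant terms}

\begin{Proposition}\label{chain}
Assume (U), with $\alpha$ not Brjuno. There are levels $m_0<m_1<\cdots$ and functions $f_i\in\cU$ such that the numbers $\varrho_0=1$ and $\varrho_i=\varrho_{m_i}(f_i)$, $i\ge1$, are defined and satisfy
\begin{equation}\label{chaineq}
\varrho_{i+1}\le\frac{\varrho_i}2,\qquad\sum_{m_i<n<m_{i+1}}\ell_n\le C\varrho_i,\qquad a_{m_{i+1}}(f_{i+1})\ge\exp(-C\varrho_iq_{m_{i+1}}).
\end{equation}
\end{Proposition}
\begin{proof}
Let $f_0$ be the centre of $\cU$ and let $m_0$ be large. Suppose that $(f,m,\varrho)=(f_i,m_i,\varrho_i)$ has been constructed. For each $n>m$ we have $\varrho q_n\ge\ln q_n$. By Proposition \ref{seeds}, $f$ has a seed of degree $C_*\varrho q_n$ at level $n$. Put $C_1=C_0C_*$. Let $N$ be the first level with $\sum_{m<n\le N}\ell_n>C_2\varrho$, where $C_2$ is a large constant. We shall choose $m'=m_{i+1}$ in $(m,N]$, which gives the middle inequality of \eqref{chaineq}.

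\emph{Case 1: $\ell_{m'}\ge C_1\varrho$ for some $m'\in(m,N]$.} Proposition \ref{direct} gives $f'$ with
\[
a_{m'}(f')\ge e^{-C_1\varrho q_{m'}/2}\ge q_{m'+1}^{-1/2}.
\]
Since $a_{m'}(f')\le Cq_{m'}^{-p}$, we get $\varrho_{m'}(f')\le2q_{m'+1}^{-2\kappa}\le1/q_{m'}\le\varrho/2$.

\emph{Case 2: $\ell_n<C_1\varrho$ for all $n\in(m,N]$.} We first bound the contribution to $\sum\ell_n$ of the levels that are not Liouville. Those with $q_n\ge\varrho^{-1/\kappa}$ contribute at most $\sum q_n^{-\kappa}\le C\varrho$. Those with $q_{n+1}<\varrho^{-1/\kappa}$ contribute at most $C\ln(1/\varrho)/q_{m+1}\le C\varrho$. At most one level remains, and it contributes at most $C_1\varrho$. So if $C_2$ is large, the Liouville levels in $(m,N]$ contribute at least $C_2\varrho/2$.

We claim that there are a Liouville level $m'\in(m,N]$ and $f'$ with
\begin{equation}\label{crisis}
a_{m'}(f')\ge q_{m'}^{-1/2}/q_{m'+1}.
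\end{equation}
Let $n$ be the first Liouville level after $m$. If $\Lambda_n(f)>q_n^{2\kappa}$, then $f$ has a seed of degree $C_*q_n^{1-2\kappa}=o(\ln q_{n+1})$. Proposition \ref{direct} then gives \eqref{crisis} with $m'=n$. Otherwise, Lemma \ref{start} gives an active family at level $n$. Its slope is at most $C\varrho$, because $q_n^{-2\kappa}\le\ell_n\le C_1\varrho$, and this $C$ does not depend on $C_2$. Apply Proposition \ref{cascade} at the successive Liouville levels. Each occurrence of alternative (ii) at a level $j$ lowers the slope by $\ell_j/4$ and leaves it positive. If $C_2$ is large, alternative (i) must therefore occur by level $N$. This proves the claim.

From \eqref{crisis} we get $a_{m'}(f')\ge q_{m'+1}^{-2}\ge e^{-2C_1\varrho q_{m'}}$. We also get $\varrho_{m'}(f')\le2q_{m'}^{-1/2}\le\varrho/2$, since $C_1\varrho\ge q_{m'}^{-\kappa}$.

In both cases take $f_{i+1}=f'$. Then $\|f_{i+1}-f_i\|_{s,r}\le C/q_{m_i+1}$, so the construction stays in $\cU$ when $m_0$ is large.
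\end{proof}

\subsection{Proof of Theorem \ref{smooth}(b)}
Let $\cR(\alpha)=\infty$. Then $\alpha$ is not Brjuno. Fix $\rho$ as in Section \ref{create}, and suppose that the $C^\infty$ rotations reducible elements of $\cX_\rho$ do not form a meagre set. Then, for some integer $A$, those having a fibred conjugacy with $\|h\|_{C^{p+2}}\le A$ and $A^{-1}\le1+\partial_\theta h\le A$ are dense in a ball. By the Arzel\`a--Ascoli theorem, (U) holds on that ball.

Take the sequences of Proposition \ref{chain}. For $n>m_0$ put $\Delta_n=C_3\varrho_i$ if $n=m_{i+1}$, and $\Delta_n=2\ell_n$ otherwise. By \eqref{chaineq}, $r_n=\sum_{j\ge n}\Delta_j$ is finite, and $r_{m_i+1}\le C(1+C_3)\varrho_i$.

If $n$ is large and is not one of the $m_i$, then
\[
\ln(q_n+r_{n+1}q_{n+1})\le2\ln q_{n+1}=q_n\Delta_n .
\]
Now let $n=m_{i+1}$ and $a=a_n(f_{i+1})$. By \eqref{varrho}, $r_{n+1}q_{n+1}\le C(1+C_3)a^{-b}$. So for large $i$,
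\[
\ln(q_n+r_{n+1}q_{n+1})\le2\ln q_n+b\ln(1/a)\le C'\varrho_iq_n ,
\]
with $C'$ independent of $C_3$. Taking $C_3=C'$, we get $r_n\ge\Theta_n(r_{n+1})$ for all large $n$. By Lemma \ref{super}, $\cR(\alpha)<\infty$, a contradiction. \qed

\subsection{Proof of Theorem \ref{analytic}(b)}
Let $\alpha$ be non-Brjuno, and fix $\rho$ as before. Suppose that the $C^\omega$ rotations reducible elements of $\cX_\rho$ do not form a meagre set. Argue as above, with Montel's theorem in place of the Arzel\`a--Ascoli theorem. We obtain (U), with $h_f$ and $g_f$ bounded on a complex strip independent of $f\in\cU$. Hence $a_n(f)\le Ce^{-cq_n}$ on $\cU$. This contradicts the last inequality of \eqref{chaineq}, since $\varrho_i\to0$. \qed

\end{document}
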